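\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\ls}{\lesssim}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent\emph{Step #1.}}
\DeclareMathOperator{\sgn}{sgn}

\title[The dynamic $\Phi^4$ model without conditions at infinity]{The dynamic $\Phi^4$ model in the whole space without conditions at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

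\begin{document}

\begin{abstract}
We prove that the dynamic $\Phi^4$ model on $\R^2$ and on $\R^3$ is globally well-posed for every initial datum in $L^1_{\loc}+B^{-2/3}_{3,3,\loc}$, with no growth condition on the datum or on the solution. These are exactly the initial values of the solutions whose cubic term is locally integrable up to time zero. In the plane, we cover every $P(\Phi)_2$ model, show that uniqueness fails if the datum is only attained in the sense of distributions, and characterise the sequences of data along which solutions converge.
\end{abstract}
\maketitle

\section{Introduction}

This paper determines the initial data for which one can solve the equation
\begin{equation}\label{e:X}
\left\{\begin{array}{l}
\partial_tX=\Delta X+{:}P(X){:}+\xi,\qquad\text{on }\R_+\times\R^2,\\
X(0,\cdot)=X_0,
\end{array}\right.
\end{equation}
and its cubic analogue on $\R^3$. In \eqref{e:X}, $\xi$ is a space-time white noise, $P$ is a real polynomial of odd degree $m\ge3$ with negative leading coefficient, and the colons stand for Wick renormalisation. The dynamic $\Phi^4$ model is the case $P(x)=-x^3+\mu x$.

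Strong solutions on the torus go back to Da Prato and Debussche \cite{DPD}. Mourrat and Weber \cite{MW} solved the $\Phi^4$ equation in the plane. Their datum lies in a polynomially weighted Besov space of regularity $-\alpha$, with $\alpha$ sufficiently small, and their solution is unique in another polynomially weighted space. Gubinelli and Hofmanov\'a \cite{GH} treated $\R^2$ and $\R^3$ in weighted H\"older spaces, and Bauerschmidt, Dagallier and Weber \cite{BDW} sharpened the weights in the plane. Duch, Hairer, Yi and Zhao \cite{DHYZ} constructed the dynamics on $\R^3$ for all data of H\"older regularity $-\frac12-\kappa$ with weight $(1+|x|)^{-\kappa}$, where $\kappa=10^{-4}$. This is also the state space in the recent work of Peroni and Weber \cite{PW}. All of these theorems restrict the growth of both the datum and the solution.

For the heat equation such restrictions are unavoidable. Superlinear damping can make them superfluous, as Brezis \cite{Br} showed for deterministic equations with a monotone non-linearity, but renormalisation destroys monotonicity. Moinat and Weber \cite{MoW} proved that the damping still gives local bounds which are independent of all initial and boundary values. These bounds are of order $t^{-1/2}$. They make neither the cubic term nor the potential of the linearised equation integrable at $t=0$, and so they do not settle the Cauchy problem.

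As for local regularity, Chevyrev, Oh and Wang \cite{COW} observed that the deterministic cubic heat equation on the torus is well-posed in $B^{-2/3}_{\infty,3}$, and proved norm inflation in $B^{-2/3}_{p,q}$ for $q>3$. Sums of $L^1$ and a space of negative order are familiar from the deterministic theory of absorption with measure data \cite{BP,GM,MV}. We show that such a sum is the exact space of data for \eqref{e:X}.

\subsection{Statement of the main results}

Write $\cL=\partial_t-\Delta$. Let $Z$ solve $\cL Z=\xi$ with $Z(0)=0$, and let $Z^{:k:}$ be its renormalised powers, with $Z^{:0:}=1$ (see Section~\ref{s:stoch}). Following \cite{DPD,MW}, we call $X$ a \emph{solution} if $v=X-Z$ is locally H\"older continuous on $(0,\infty)\times\R^2$ and satisfies there, in the sense of distributions,
\begin{equation}\label{e:v2}
\cL v=\sum_{k=0}^m\frac1{k!}P^{(k)}(v)\,Z^{:k:}.
\end{equation}
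This definition asks for nothing as $t\to0$ or as $|x|\to\infty$.

Let $\cE=L^1_\loc+B^{-2/m}_{m,m,\loc}$ be the space of distributions on $\R^d$ for which all the seminorms
\[
\|f\|_{\cE,R}=\inf\big\{\|h_1\|_{L^1(\R^d)}+\|h_2\|_{B^{-2/m}_{m,m}(\R^d)}\ :\ f=h_1+h_2\text{ on }\{|x|<R\}\big\}
\]
are finite, with the topology that they define. For functions of space and time, $L^m_\loc$ always means $L^m_\loc([0,\infty)\times\R^d)$, so it includes integrability up to time zero.

\begin{thm}[Well-posedness in the plane]\label{t:main}
With probability one, the following statements hold.
\begin{enumerate}
\item[(i)] For every $X_0\in\cE$, there is exactly one solution such that $X(t)\to X_0$ in $\cE$ as $t\to0$. The map $X_0\mapsto X-Z$ is continuous from $\cE$ to $L^m_\loc\cap C((0,\infty)\times\R^2)$.
\item[(ii)] For every solution, the following are equivalent: \emph{(a)} $X-Z\in L^m_\loc$; \emph{(b)} $X(t)$ converges in $\cE$ as $t\to0$; \emph{(c)} $X(t_n)$ is bounded in $\cE$ along some sequence $t_n\to0$.
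\end{enumerate}
In particular, a distribution $X_0$ is the initial value of a solution with $X-Z\in L^m_\loc$ if and only if $X_0\in\cE$, and this solution is then unique.
\end{thm}

\begin{rem}
The space $\cE$ contains every locally integrable function and every distribution of local H\"older regularity above $-2/m$, whatever its growth. It contains the data of \cite{MW,BDW}, and the solutions constructed there agree with ours. It does not contain all of $B^{-2/m}_{\infty,\infty}$, since $\cE\subset B^{-2/m}_{1,m,\loc}$ excludes $\sum_k2^{2k/m}\cos(2^kx_1)$.
\end{rem}

In three dimensions, the definition of a solution involves a further change of unknown, due to Jagannath and Perkowski \cite{JP}. It is again purely local. We give it in Section~\ref{s:3d}, together with the field $Z$, the mollified noise $\xi_\delta$ and the usual constants $C_1,C_2$, which depend on $\delta$.

\begin{thm}[Well-posedness in three dimensions]\label{t:3d}
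Theorem~\ref{t:main} holds, with $m=3$, for the dynamic $\Phi^4$ model on $\R^3$. Moreover, for every $X_0\in\cE$, the solution $X$ is the limit in probability, in the sense of distributions and as $\delta\to0$, of the solutions of
\begin{equation}\label{e:Xdelta}
\cL X_\delta=-X_\delta^3+(\mu+3C_1-9C_2)X_\delta+\xi_\delta,\qquad X_\delta(0)=X_0 .
\end{equation}
\end{thm}

One may hope that convergence of $X(t)$ to $X_0$ in the sense of distributions is enough for uniqueness; see \cite{DY} for a discussion of whether non-uniqueness can occur in $\Phi^4$ equations. This fails for every datum, including $X_0=0$.

\begin{thm}[Non-uniqueness]\label{t:non}
In the plane, with probability one, for every $X_0\in\mathcal D'(\R^2)$ there are infinitely many solutions such that $X(t)\to X_0$ in $\mathcal D'(\R^2)$ as $t\to0$.
\end{thm}

Outside of $\cE$, a datum is therefore best described by an approximating sequence. The last theorem says which sequences produce a limit. It assumes no bound on the sequence.

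\begin{thm}[Arbitrary sequences of data]\label{t:seq}
In the plane, let $(X^n_0)$ be any deterministic sequence in $\cE$. Let $X^n$ be the corresponding solutions of \eqref{e:X}, and let $u^n\in L^m_\loc$ be the solutions of $\cL u=P(u)$ with the same data. Then $X^n-Z$ converges in probability, locally uniformly on $(0,\infty)\times\R^2$, if and only if $u^n$ converges locally uniformly on this set. The limit of $X^n$ is then a solution. It depends only on $u=\lim u^n$, and it determines $u$.
\end{thm}

\begin{rem}
For instance, if $P$ is odd, then one can start \eqref{e:X} from $+\infty$ on a half-plane and $-\infty$ on its complement. Indeed, for $X^n_0=n\sgn(x_1)$, the sequence $u^n$ is monotone on each half-plane, and it is locally bounded by Proposition~\ref{p:cdi}.
\end{rem}

\begin{rem}
We do not prove Theorems~\ref{t:non} and~\ref{t:seq} in three dimensions.
\end{rem}

\subsection{Organisation of the paper}
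The proofs rest on one observation. On a parabolic cylinder of size $\sqrt t$ at time $t$, every solution is regular, and the terms involving the noise can be written as $\cL w+g$ for two functions $w$ and $g$ that are controlled by a local average of the solution. After subtracting $w$, one can use Kato's inequality. The leading non-linearity, which is too large to be treated perturbatively, then enters with a good sign.

Section~\ref{s:heat} collects the linear tools. Section~\ref{s:stoch} reduces Theorem~\ref{t:main} to a deterministic statement in arbitrary dimension. That statement is proved in Sections~\ref{s:apriori} (a priori estimates), \ref{s:exist} (existence) and~\ref{s:uniq} (uniqueness). Theorems~\ref{t:non}, \ref{t:seq} and~\ref{t:3d} are proved in Sections~\ref{s:non}, \ref{s:seq} and~\ref{s:3d}, which are independent of each other.

\subsection{Notation}
We write $z=(t,x)\in\R^{1+d}$, $|z|=|t|^{1/2}+|x|$, $B_R=\{|x|<R\}$ and $Q_r=(-r^2,0)\times B_r$. The heat kernel is denoted by $p$. We set
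\[
f^{z,\rho}(s,y)=f(t+\rho^2s,x+\rho y),\qquad \psi^\lambda_z(s,y)=\lambda^{-d-2}\psi\big(\tfrac{s-t}{\lambda^2},\tfrac{y-x}\lambda\big),
\]
and $[f]_{z,\rho}$ is the average of $|f|$ over $z+Q_\rho$. A \emph{test function} is a smooth function $\psi$ supported in the unit ball with $\|\psi\|_{C^2}\le1$.

\section{Local estimates for the heat operator}\label{s:heat}

\subsection{Parabolic H\"older spaces}
For $\beta\in(0,2)\setminus\{1\}$, let $\cC^\beta$ be the usual parabolic H\"older space on $\R^{1+d}$. For $\beta\in(-2,0)$, let $\cC^\beta$ be the space of distributions such that $|\langle f,\psi^\lambda_z\rangle|\ls\lambda^\beta$ uniformly over $z$, $\lambda\le1$ and test functions $\psi$. For an open set $O$, we let $\|f\|_{\beta,O}$ be the infimum of the $\cC^\beta$ norms of the extensions of $f|_O$. The norm at the point $z$ and at scale $\rho$ is
\[
\|f\|_{\beta;z,\rho}=\|f^{z,\rho}\|_{\beta,Q_1}.
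\]
If $\beta<0$, $\rho\le1$ and $z+Q_\rho\subset O$, then
\begin{equation}\label{e:scal}
\|f\|_{\beta;z,\rho}\ls\rho^\beta\|f\|_{\beta,O}.
\end{equation}

We use the following standard facts freely (see e.g.\ \cite{H} for the first two).
\begin{itemize}
\item If $\beta<0<\beta+\beta'$, then $\|fg\|_{\beta,O}\ls\|f\|_{\beta,O}\|g\|_{\beta',O}$. The spaces of positive exponent are algebras.
\item If $f$ is supported in a fixed bounded set and $\beta\in(-2,0)\setminus\{-1\}$, then $\|p*f\|_{\cC^{\beta+2}}\ls\|f\|_{\cC^\beta}$ (Schauder estimate).
\item For $r\in[1,2]$ and $\eta\in(0,1)$, we have $\|f\|_{5/4,Q_r}\le\eta\|f\|_{4/3,Q_r}+C\eta^{-C}\|f\|_{L^1(Q_r)}$.
\item Bounded sets of $\cC^\beta_\loc$ are relatively compact in $\cC^{\beta'}_\loc$ for $\beta'<\beta$.
\end{itemize}
We also need Kato's inequality $\cL|y|\le\sgn(y)\cL y$ in the following form. If $y$ is continuous, $\cL y$ is locally bounded and $0\le\varphi\in C^\infty_c(\R^d)$, then
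\begin{equation}\label{e:kato}
\int|y(t)|\varphi\le\int|y(s)|\varphi+\int_s^t\!\!\int\big(|y|\Delta\varphi+\sgn(y)(\cL y)\varphi\big).
\end{equation}

\begin{lem}[Interior regularity]\label{l:int}
Let $D\in\cC^{4/3}(Q_2)$ satisfy
\[
\|\cL D\|_{-2/3,Q_r}\le A\|D\|_{5/4,Q_r}+B\qquad\text{for every }r\in[1,2].
\]
Then $\|D\|_{4/3,Q_1}\le C(A)\,(\|D\|_{L^1(Q_2)}+B)$.
\end{lem}

\begin{proof}
For $1\le r<r'\le2$, take a smooth cutoff $\chi$ equal to $1$ on $Q_r$ and supported in $(-r'^2,1)\times B_{r'}$. On $\{t<0\}$, we have $\cL(\chi D)=\chi\cL D-2\nabla\chi\cdot\nabla D+D\cL\chi$. Insert extensions of $\cL D$ and $D$ on the right. Since $p$ vanishes for negative times, $\chi D$ agrees on $\{t<0\}$ with the convolution of the result with $p$. The Schauder estimate and interpolation give
\begin{align*}
\|D\|_{4/3,Q_r}&\le C(r'-r)^{-C}\big((1+A)\|D\|_{5/4,Q_{r'}}+B\big)\\
&\le\tfrac12\|D\|_{4/3,Q_{r'}}+C(A)(r'-r)^{-C'}\big(\|D\|_{L^1(Q_2)}+B\big).
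\end{align*}
It remains to iterate along $r_n=2-\lambda^n$, with $\lambda<1$ such that $\lambda^{C'}>\frac12$.
\end{proof}

\begin{lem}[Decomposition at a variable scale]\label{l:dec}
Let $\tau\ge0$, and let $\ell:(\tau,\infty)\to(0,1]$ be smooth, with $\ell(t)^2<t$ and $|\ell\ell'|\le1$. For every $G\in\cC^{-2/3}_\loc((0,\infty)\times\R^d)$, there are continuous functions $w,g$ on $(\tau,\infty)\times\R^d$ such that
\[
G=\cL w+g,\qquad \ell(t)^{-2}|w(z)|+|g(z)|\le C(d)\,\|G\|_{-2/3;z,\ell(t)} .
\]
\end{lem}

\begin{proof}
Let $\chi$ be smooth, equal to $1$ near the origin and supported in $(-\frac14,\frac14)\times B_{1/2}$. With $\ell=\ell(t)$, set
\[
k(z,z')=p(z-z')\,\chi\big(\tfrac{t-t'}{\ell^2},\tfrac{x-x'}\ell\big),\qquad w(z)=\langle G,k(z,\cdot)\rangle .
\]
To define the pairing, decompose $k(z,\cdot)$ dyadically around $z$. The $n$-th piece is a bounded multiple of $(2^{-n}\ell)^2$ times a test function at scale $2^{-n}\ell$. It is smooth and supported in the closure of $z+Q_{\ell/2}$, so its pairing with $G$ only involves the restriction of $G$ to $z+Q_\ell$. This pairing is at most $C\ell^22^{-4n/3}\|G\|_{-2/3;z,\ell}$. Summing over $n$ gives the continuity of $w$ and the bound on it.

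We have $\cL_zk(z,\cdot)=\delta_z+\tilde k(z,\cdot)$, where every term of $\tilde k$ carries a derivative of $\chi$. Since $|\ell'/\ell|\le\ell^{-2}$, the function $\tilde k(z,\cdot)$ is a bounded multiple of a test function at scale $\ell$, with the same support property. We take $g(z)=-\langle G,\tilde k(z,\cdot)\rangle$. The identity $G=\cL w+g$ is clear for smooth $G$, and follows in general by mollification.
\end{proof}

\subsection{Initial traces}
Let $m'=m/(m-1)$. The space $B^{-2/m}_{m,m}$ is the dual of $B^{2/m}_{m',m'}$. The characterisation of Besov spaces by the heat flow \cite[Section~2.6.4]{T} gives
\begin{equation}\label{e:thermic}
\|e^{t\Delta}h\|_{L^m((0,1)\times\R^d)}\ls\|h\|_{B^{-2/m}_{m,m}},\qquad
\sum_{i=0}^2\|\nabla^ie^{t\Delta}h\|_{L^{m'}((0,1)\times\R^d)}\ls\|h\|_{B^{2/m}_{m',m'}} .
\end{equation}
Note also that $C_c^\infty$ is dense in $\cE$.

\begin{lem}[Trace lemma]\label{l:trace}
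Let $y$ be continuous on $O=(0,1)\times B_R$, with $y\in L^m(O)$ and $\cL y\in L^1(O)$, and let $\chi\in C^\infty_c(B_R)$. Then $\chi y(t)$ converges in $L^1+B^{-2/m}_{m,m}$ as $t\to0$. If the limit belongs to $L^1$, then the convergence holds in $L^1$.
\end{lem}

\begin{proof}
The function $\tilde y=\chi y$ satisfies $\cL\tilde y=k_1+\operatorname{div}k_2$, where $k_1=\chi\cL y+y\Delta\chi\in L^1$ and $k_2=-2y\nabla\chi\in L^m$. Take $\zeta\in C^\infty_c([0,\frac12))$ with $\zeta(0)=1$. For $s\in(0,\frac12)$, integrating the derivative of $t\mapsto\zeta(t)e^{t\Delta}\tilde y(s+t)$ gives
\[
\tilde y(s)=-\int_0^{1/2}e^{t\Delta}\Big[\zeta(t)\,(k_1+\operatorname{div}k_2+2\Delta\tilde y)(s+t)+\zeta'(t)\,\tilde y(s+t)\Big]dt .
\]
The term with $k_1$ defines a bounded map from $L^1$ in space-time to $L^1(\R^d)$. By duality and \eqref{e:thermic}, the other terms define bounded maps from $L^m$ in space-time to $B^{-2/m}_{m,m}$. Time translations are continuous in $L^1$ and in $L^m$, so $\tilde y(s)$ has a limit $\tilde y_0$. By Duhamel's formula,
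\[
\|\tilde y(t)-e^{t\Delta}\tilde y_0\|_{L^1}\ls\int_0^t\big(\|k_1(s)\|_{L^1}+(t-s)^{-1/2}\|k_2(s)\|_{L^1}\big)ds .
\]
This tends to $0$, because $k_2\in L^m$ has compact support and $m>2$.
\end{proof}

\section{The Wick powers and the remainder equation}\label{s:stoch}

We now isolate the properties of the noise that will be used. Fix $d\ge1$, an odd integer $m\ge3$ and $\gamma\in(0,2/m)$. We study the equation
\begin{equation}\label{e:v}
\cL v=\Psi(v):=-av^m+b\cdot\nabla v+\sum_{j=0}^{m-1}f_jv^j\qquad\text{on }(0,\infty)\times\R^d .
\end{equation}
The \emph{coefficients} are a positive continuous function $a$ and distributions $b\in\cC^{-1/8}_\loc$ and $f_j\in\cC^{-\gamma}_\loc$, all defined on $\R^{1+d}$. A \emph{solution} of \eqref{e:v} is a function in $\cC^{4/3}_\loc((0,\infty)\times\R^d)$ that satisfies it in the sense of distributions. An \emph{$L^m$-solution} is a solution that belongs to $L^m_\loc$. We set
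\[
K(T,R)=2+\|b\|_{-1/8,O}+\sum_j\|f_j\|_{-\gamma,O},\qquad O=(0,T)\times B_{R+1}.
\]

\begin{defi}
The coefficients are \emph{admissible} if $a$ and $1/a$ are bounded and if, for all $T,\eps>0$, we have $K(T,R)=O(R^\eps)$ as $R\to\infty$.
\end{defi}

\begin{thm}[Well-posedness of the remainder equation]\label{t:det}
Let the coefficients be admissible. For every $v_0\in\cE$, there is exactly one solution of \eqref{e:v} such that $v(t)\to v_0$ in $\cE$ as $t\to0$. The map $v_0\mapsto v$ is continuous from $\cE$ to $L^m_\loc\cap C((0,\infty)\times\R^d)$. For any solution, the following are equivalent: \emph{(a)} $v\in L^m_\loc$; \emph{(b)} $v(t)$ converges in $\cE$ as $t\to0$; \emph{(c)} $v(t_n)$ is bounded in $\cE$ along some sequence $t_n\to0$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{t:main} from Theorem~\ref{t:det}]
Let $\mathsf Z_k(t)$ be the $k$-th Wick power of $Z(t)$ with respect to its own covariance. As in \cite[Section~5]{MW}, the powers renormalised with a time-independent constant are
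\[
Z^{:k:}=\sum_{2i\le k}\frac{k!}{i!\,(k-2i)!}\Big(-\frac{\mathfrak c(t)}2\Big)^i\mathsf Z_{k-2i},\qquad \mathfrak c(t)=\frac{\log(1/t)}{8\pi}.
\]
We extend them by zero to negative times. It is proved in \cite[Section~5]{MW} that for every $k$, every $\alpha>0$ and every sufficiently large $q<\infty$, the process $\mathsf Z_k$ is almost surely continuous on $\R_+$ with values in the space $B^{-\alpha}_{q,q}$ built on the measure $(1+|x|^2)^{-3/2}dx$. By Besov embedding, the norm of $\mathsf Z_k(t)$ in $B^{-\alpha-2/q}_{\infty,\infty}(B_R)$ is then $O(R^{3/q})$, uniformly over $t\le T$. The average of $|\mathfrak c|^i$ over a time interval of length $\lambda^2$ grows only logarithmically in $1/\lambda$. Hence, almost surely, for all $k,T$ and all small $\gamma,\eps>0$, the norm of $Z^{:k:}$ in $\cC^{-\gamma}((-T,T)\times B_R)$ is $O(R^\eps)$.

On this event, \eqref{e:v2} has the form \eqref{e:v} with admissible coefficients, $a$ constant and $b=0$. A locally H\"older solution of \eqref{e:v2} belongs to $\cC^{4/3}_\loc$ by the Schauder estimate. Finally, $Z(t)\to0$ in $\cE$ as $t\to0$.
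\end{proof}

\section{A priori estimates}\label{s:apriori}

The estimates of this section are local and do not use admissibility. Set
\[
\nu=\frac2{m-1}\le1,\qquad\theta=\min\Big(\frac78,\ \nu-\gamma\Big)>0 .
\]
Given $K\ge K(T,R)$, we work below the scale
\[
r(t)=\tfrac18\min\big(\sqrt t,\ K^{-1/\theta}\big).
\]
From now on, all constants may depend on $d$, $m$, $\gamma$, and on a bound $a_0$ for $a$ and $1/a$ on the region under consideration.

The first estimate is of the same type as that of \cite{MoW}. We prove it by a blow-up argument, in the manner of \cite{PQS}. Rescaling was used to derive a priori bounds for singular equations in \cite{CG}.

\begin{prop}[Universal bound]\label{p:cdi}
For every solution $v$, every $z=(t,x)\in(0,T]\times B_R$ and every $\rho\le r(t)$,
\[
\|v\|_{4/3;z,\rho}\ls1+[v]_{z,2\rho}\le1+\sup_{z+Q_{2\rho}}|v|\ls\rho^{-\nu},
\]
with constants independent of $K$, $T$ and $R$. In particular, the set of solutions is compact in $\cC^{5/4}_\loc((0,\infty)\times\R^d)$.
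\end{prop}

\begin{proof}
\emph{Step 1.} The function $\rho^\nu v^{z,\rho}$ solves \eqref{e:v} with the coefficients
\begin{equation}\label{e:resc}
a^{z,\rho},\qquad\rho\,b^{z,\rho},\qquad\rho^{\nu(m-j)}f_j^{z,\rho}.
\end{equation}
By \eqref{e:scal}, this rescaling multiplies the norms of $b$ and $f_j$ by at most $C\rho^\theta$, and that of $f_0$ by at most $C\rho^{\nu+\theta}$.

Suppose next that $|v|$ and the norms of $b$ and $f_j$ are bounded by $A$ on $Q_2$. We have $\|v^j\|_{3/4,Q_r}\ls A^{j-1}\|v\|_{5/4,Q_r}$ for $j\ge1$, so Lemma~\ref{l:int} gives
\begin{equation}\label{e:unit}
\|v\|_{4/3,Q_1}\le C(A)\big(\|v\|_{L^1(Q_2)}+\|f_0\|_{-\gamma,Q_2}\big).
\end{equation}

\step2 We claim that if $v\in\cC^{4/3}(Q_4)$ solves the equation on $Q_4$, with the norms of $b$ and $f_j$ at most $A$, then $|v|\le C(A)$ on $Q_2$. Let $\varrho(t,x)=\min(\sqrt{9+t},3-|x|)$. It is enough to bound the maximum of $\varrho|v|^{1/\nu}$ over $\overline{Q_3}$.

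Assume that these maxima diverge along a sequence of coefficients and solutions $v_n$. Let $z_n$ be a maximiser and $\rho_n=|v_n(z_n)|^{-1/\nu}$. Then $L_n=\varrho(z_n)/(2\rho_n)\to\infty$ and $\rho_n\to0$. Since $\varrho\ge\varrho(z_n)/2$ on $z_n+Q_{\varrho(z_n)/2}$, the functions $U_n=\rho_n^\nu v_n^{z_n,\rho_n}$ satisfy $|U_n|\le2^\nu$ on $Q_{L_n}$, and $|U_n(0)|=1$. Their coefficients $b$ and $f_j$ tend to zero in norm.

By \eqref{e:unit}, a subsequence converges locally uniformly on $\{t\le0\}$ to a bounded function $U$. We have $|U(0)|=1$ and $\cL U=-\bar aU^m$, where $\bar a\ge1/a_0$ is a weak-$*$ limit of the rescaled coefficients $a$. Kato's inequality gives $\cL|U|\le-|U|^m/a_0$. Comparing with the ordinary differential equation started at time $-s$, we get $|U(0)|\ls s^{-1/(m-1)}$ for every $s>0$. This is a contradiction.

\step3 Since $K\rho^\theta\le1$ and $z+Q_{4\rho}\subset(0,T)\times B_{R+1}$, we can apply Step~2 and then \eqref{e:unit} to $\rho^\nu v^{z,\rho}$. The last assertion follows because $\Psi$ is continuous on $\cC^{5/4}_\loc$.
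\end{proof}

We will use Lemma~\ref{l:dec} with the scale function
\begin{equation}\label{e:ell}
\ell(t)=c\,\big((t-\tau)^{-1}+K^{2/\theta}\big)^{-1/2},\qquad0<c\le\tfrac1{32}.
\end{equation}
It is increasing, it satisfies $4\ell(t)\le r(t)$, and $\ell^2$ is $c^2$-Lipschitz. In particular, $t-4\ell(t)^2>\tau$, and $\ell(s)$ is comparable to $\ell(t)$ for $s\in[t-4\ell(t)^2,t]$.

For the rest of this section, we take $\tau=0$, $c=\frac1{32}$ and $T=1$, and we allow constants to depend on $K$ and $R$. We write $\bar v(z)=1+[v]_{z,2\ell(t)}$.

\begin{lem}[Removing the rough terms]\label{l:rough}
There is $\kappa=\kappa(m,\gamma)\in(0,1)$ such that for every solution $v$, there are continuous functions $w,g$ with
\begin{equation}\label{e:vw}
\cL(v-w)=-av^m+g
\end{equation}
and such that, on $(0,1]\times B_R$,
\begin{equation}\label{e:wg}
|w|\ls\ell^{-1},\qquad|g|+\ell^{-2}|w|+|w|^m\ls\ell^\kappa\bar v^m+\ell^{\kappa-2}.
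\end{equation}
Moreover, for $t\le1$,
\begin{equation}\label{e:wgint}
\|w(t)\|_{L^1(B_R)}+\int_0^t\!\!\int_{B_R}\big(|g|+|w|^m\big)\ls t^{\kappa/2}\Big(1+\int_0^t\!\!\int_{B_{R+1}}|v|^m\Big).
\end{equation}
\end{lem}

\begin{proof}
Apply Lemma~\ref{l:dec} to $G=b\cdot\nabla v+\sum_jf_jv^j$. By Proposition~\ref{p:cdi} and \eqref{e:scal},
\[
|g|+\ell^{-2}|w|\ls\ell^{-9/8}\bar v+\ell^{-\gamma}\bar v^{m-1}.
\]
Since $\bar v\ls\ell^{-\nu}$, this gives $|w|\ls\ell^\theta\bar v\ls\ell^{-1}$. By Young's inequality, the right-hand side of the display is at most a constant times
\[
\ell^\kappa\bar v^m+\ell^{-(9/8+\kappa/m)m'}+\ell^{-\gamma m-\kappa(m-1)} .
\]
As $\frac98m'\le\frac{27}{16}<2$ and $\gamma m<2$, we obtain \eqref{e:wg} for small $\kappa\le\theta$. Jensen's inequality gives
\[
\int_{B_R}\bar v(t)^m\ls1+\ell(t)^{-2}\int_{t-4\ell(t)^2}^t\int_{B_{R+1}}|v|^m ,
\]
and \eqref{e:wgint} follows by Fubini's theorem, since $\ell(t)$ is comparable to $\sqrt t$.
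\end{proof}

\begin{prop}[Initial trace]\label{p:trace}
Let $v$ be an $L^m$-solution. Then $v(t)$ has a limit $v_0$ in $\cE$ as $t\to0$, which we call the trace of $v$. If $v_0\in L^1_\loc$, then $v(t)\to v_0$ in $L^1_\loc$. If two $L^m$-solutions have the same trace, then their difference tends to $0$ in $L^1_\loc$ as $t\to0$.
\end{prop}

\begin{proof}
By \eqref{e:vw} and \eqref{e:wgint}, Lemma~\ref{l:trace} applies to $v-w$, and to the difference of two such functions. Moreover, $w(t)\to0$ in $L^1(B_R)$, and $R$ is arbitrary.
\end{proof}

\begin{prop}[A priori estimate in $L^m$]\label{p:Lm}
There are $C<\infty$ and $T_0\in(0,1]$, depending on $R$ and on an upper bound for $K(1,R+2)$, with the following property. If the trace of an $L^m$-solution $v$ equals $h_1+h_2$ on $B_{R+2}$, with $h_1\in L^1$ and $h_2\in B^{-2/m}_{m,m}$, then for $t\le T_0$,
\[
\int_0^t\!\!\int_{B_R}|v|^m\le C\Big(\|h_1\|_{L^1}+\int_0^t\|e^{s\Delta}h_2\|_{L^m}^m\,ds+t^{\kappa/2}\Big).
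\]
\end{prop}

\begin{proof}
Take $w,g$ from Lemma~\ref{l:rough} on $B_{R+2}$, and set $V(t)=e^{t\Delta}h_2$ and $y=v-w-V$. Let $\varphi=\chi^4$, where $\chi\in C^\infty_c(B_{R+1})$ takes values in $[0,1]$ and equals $1$ on $B_R$. By Lemma~\ref{l:trace}, $\varphi y(s)\to\varphi h_1$ in $L^1$ as $s\to0$.

Where $|v|>|w+V|$, the functions $y$ and $v$ have the same sign. It follows that, everywhere,
\[
\sgn(y)\cL y\le-a|v|^m+2a|w+V|^m+|g| .
\]
We also have $|y|\ls\ell^{-1}+|V|^m$. Write $I(t)=\int_0^t\!\int|v|^m\varphi$, which is finite by assumption. Then \eqref{e:kato} and \eqref{e:wg} give
\[
I(t)\ls\|h_1\|_{L^1}+\int_0^t\|V(s)\|^m_{L^m}\,ds+t^{\kappa/2}+t^{\kappa/2}\int_0^t\!\!\int\bar v^m\varphi .
\]
If $|x-x'|\le2\ell$, then $\varphi(x)\ls\varphi(x')+\ell^4$. Moreover, $\ell^4|v|^m\ls\ell^{4-\nu m}\le1$ on $z+Q_{2\ell}$, because $\nu m\le3$. By Jensen's inequality and Fubini's theorem, the last integral is thus at most $C(1+I(t))$. For small $t$, the term containing $I(t)$ can be absorbed on the left.
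\end{proof}

\section{Construction of solutions}\label{s:exist}

We obtain existence, and later continuity, from a compactness statement. A sequence of coefficients is said to \emph{converge} if $a^n\to a$ locally uniformly, and if $b^n\to b$ and $f^n_j\to f_j$ as distributions while staying bounded in $\cC^{-1/8}_\loc$ and $\cC^{-\gamma}_\loc$ respectively.

\begin{thm}[Compactness and existence]\label{t:exist}
Let $v^n$ be $L^m$-solutions for a convergent sequence of coefficients, with traces $v^n_0\to v_0$ in $\cE$. Then a subsequence converges, in $L^m_\loc$ and locally uniformly on $(0,\infty)\times\R^d$, to an $L^m$-solution of the limiting equation with trace $v_0$. Consequently, for any coefficients, every $v_0\in\cE$ is the trace of an $L^m$-solution.
\end{thm}

\begin{proof}
\emph{Step 1.} By Proposition~\ref{p:cdi}, a subsequence converges in $\cC^{5/4}_\loc((0,\infty)\times\R^d)$ to some $v\in\cC^{4/3}_\loc$. Since $b^n\to b$ in $\cC^{-1/5}_\loc$ and $f^n_j\to f_j$ in $\cC^{-2/3}_\loc$, the products converge, and $v$ is a solution.

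\step2 Fix $R$ and $\eta>0$, and write $v_0=h_1+h_2$ on $B_{R+2}$. By moving an element of $C^\infty_c$ from $h_1$ to $h_2$, we can arrange that $\|h_1\|_{L^1}\le\eta$. On $B_{R+2}$, we then have $v^n_0=h^n_1+h^n_2$ with $h^n_1\to h_1$ in $L^1$ and $h^n_2\to h_2$ in $B^{-2/m}_{m,m}$. Since $\eta$ is arbitrary, Proposition~\ref{p:Lm} and \eqref{e:thermic} give
\begin{equation}\label{e:equi}
\lim_{t\to0}\ \limsup_{n\to\infty}\int_0^t\!\!\int_{B_R}|v^n|^m=0\qquad\text{for every }R.
\end{equation}
Thus $v\in L^m_\loc$, and the subsequence converges in this space. For $\psi\in C^\infty_c(B_R)$, \eqref{e:vw} yields
\[
\langle v^n(t)-v^n_0,\psi\rangle=\langle w^n(t),\psi\rangle+\int_0^t\big(\langle v^n-w^n,\Delta\psi\rangle+\langle g^n-a^n(v^n)^m,\psi\rangle\big)ds .
\]
By \eqref{e:wgint} and \eqref{e:equi}, the right-hand side vanishes as $n\to\infty$ and then $t\to0$. Hence the trace of $v$ is $v_0$.

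\step3 For existence, we cut off and mollify. This gives convergent coefficients with $b^n,f^n_j\in C^\infty_c$ and with $a^n$ smooth, positive and constant outside a compact set. We also choose $v^n_0\in C^\infty_c$ tending to $v_0$ in $\cE$. For the regularised equation, large positive constants are supersolutions and large negative constants are subsolutions. It therefore has a global bounded classical solution $v^n$ with datum $v_0^n$, and the first part applies.
\end{proof}

\section{Uniqueness of solutions}\label{s:uniq}

We now show that what happens far away has little influence on a solution, uniformly over all solutions and all starting times.

\begin{thm}[Stability and uniqueness]\label{t:uniq}
Let the coefficients be admissible, and fix $T$ and $R_0$. There are constants $C_R<\infty$ and $\eps_R$, with $\eps_R\to0$ as $R\to\infty$, such that for any two solutions, all $R\ge R_0+4$ and all $0<\tau\le t\le T$,
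\begin{equation}\label{e:stab}
\|v_1(t)-v_2(t)\|_{L^1(B_{R_0})}\le C_R\|v_1(\tau)-v_2(\tau)\|_{L^1(B_R)}+\eps_R .
\end{equation}
In particular, if $\liminf_{\tau\to0}\|v_1(\tau)-v_2(\tau)\|_{L^1(B_R)}=0$ for every $R$, then $v_1=v_2$.
\end{thm}

We deduce this from an estimate that also covers approximate solutions. For $R\ge4$, let
\[
\varphi_R(x)=\chi_R(x)^4\,e^{-\sqrt{1+|x|^2}},
\]
where $\chi_R\in C^\infty_c(B_R)$ takes values in $[0,1]$, equals $1$ on $B_{R-1}$, and is bounded in $C^2$ uniformly over $R$. Uniformly over $R$, we have
\begin{equation}\label{e:phi}
|\Delta\varphi_R|\ls\varphi_R+e^{-R}\mathbf 1_{B_R},\qquad
\varphi_R(x)\ls\varphi_R(x')+e^{-R}|x-x'|^4\quad(|x-x'|\le1).
\end{equation}

\begin{prop}[Weighted $L^1$ estimate]\label{p:L1}
Let $R\ge4$, $K\ge K(T,R)$ and $\kappa\in(0,1]$. Let $v_1,v_2\in\cC^{4/3}_\loc((0,\infty)\times\R^d)$, and set
\[
D=v_1-v_2,\qquad h=\cL D-\Psi(v_1)+\Psi(v_2).
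\]
Assume that for all $z\in(0,T]\times B_R$ and $\rho\le r(t)/2$,
\begin{equation}\label{e:hyp}
\|v_1\|_{5/4;z,\rho}+\|v_2\|_{5/4;z,\rho}\le A\rho^{-\nu},\qquad\|h\|_{-2/3;z,\rho}\le B\rho^{\kappa-2}.
\end{equation}
Then there is $C=C(A,T,\kappa)$ such that for $0<\tau\le t\le T$,
\[
\int|D(t)|\varphi_R\le\exp(CK^C)\Big(\int|D(\tau)|\varphi_R+(B+e^{-R/2})(t-\tau)^{\kappa/2}\Big).
\]
\end{prop}

\begin{proof}
Let $\ell$ be given by \eqref{e:ell} for this value of $\tau$. The constant $c$ will be chosen in Step~3, and the implicit constants before that choice do not depend on it. Set $\omega=K\ell^{\theta-2}\ge1$, and note that $\ell^2\omega\le c^\theta\le1$.

\step1 We have $\cL D+qD=G$, where
\[
q=a\,\frac{v_1^m-v_2^m}{v_1-v_2}\ge0,\qquad G=b\cdot\nabla D+FD+h,\qquad F=\sum_{j=1}^{m-1}f_j\,\frac{v_1^j-v_2^j}{v_1-v_2},
\]
the quotients being understood as polynomials. Let $z\in(\tau,T]\times B_R$ and $\ell=\ell(t)$. By \eqref{e:hyp}, we have $q\ls\ell^{-2}$ on $z+Q_{2\ell}$. By \eqref{e:hyp} and \eqref{e:scal},
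\[
\ell^{-1}\|b\|_{-1/8;z,2\ell}+\|F\|_{-2/3;z,2\ell}\ls K\ell^{-9/8}+K\ell^{-\gamma-\nu(m-2)}\ls\omega .
\]
Write $\bar D(z)=[D]_{z,2\ell}$. Since $\ell^2\omega\le1$, Lemma~\ref{l:int} applies to $D^{z,\ell}$ and gives $\|D\|_{4/3;z,\ell}\ls\bar D+B\ell^\kappa$. Therefore $\|G\|_{-2/3;z,\ell}\ls\omega\bar D+B\ell^{\kappa-2}$. By Lemma~\ref{l:dec}, we have $G=\cL w+g$ with
\begin{equation}\label{e:wgD}
\ell^{-2}|w|+|g|\ls\omega\bar D+B\ell^{\kappa-2}.
\end{equation}
The function $y=D-w$ solves $\cL y+qy=g-qw$. As $0\le q\ls\ell^{-2}$, we get
\begin{equation}\label{e:sgn}
\sgn(y)\cL y\le C\big(\omega\bar D+B\ell^{\kappa-2}\big).
\end{equation}
Note also that $|y|\ls\ell^{-1}+B\ell^\kappa$. Since $D$ is continuous at the time $\tau>0$, \eqref{e:wgD} shows that $w(t)\to0$ uniformly on $B_R$ as $t\to\tau$.

\step2 Let $S(t)=\sup_{\tau\le s\le t}\int|D(s)|\varphi_R$, which is finite, and let $B'=B+e^{-R/2}$. The cylinder $z+Q_{2\ell}$ lies between the times $\tau$ and $t$, and $|D|\ls\ell^{-1}$ on it. The second inequality in \eqref{e:phi} thus gives
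\[
\int\bar D(t)\varphi_R\ls S(t)+e^{-R}R^d\ell^3\ls S(t)+e^{-R/2}\ell^2 .
\]
We insert this into \eqref{e:wgD} and \eqref{e:sgn}, and use \eqref{e:kato} with the first inequality in \eqref{e:phi}. The result is
\begin{align*}
\int|w(t)|\varphi_R&\le C_0\big(c^\theta S(t)+B'\ell(t)^\kappa\big),\\
\int|y(t)|\varphi_R&\le S(\tau)+C_0\int_\tau^t\big(\omega S+B'\ell^{\kappa-2}\big)ds .
\end{align*}

\step3 Choose $c$ such that $C_0c^\theta\le\frac12$. Since $D=y+w$ and both right-hand sides increase with $t$,
\[
S(t)\le2S(\tau)+2C_0B'\Big(\ell(t)^\kappa+\int_\tau^t\ell^{\kappa-2}ds\Big)+2C_0\int_\tau^t\omega S\,ds .
\]
By \eqref{e:ell}, the term in parentheses is at most $CK^C(t-\tau)^{\kappa/2}$, and $\int_\tau^T\omega\le CK^C$. We conclude by Gronwall's lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:uniq}]
By Proposition~\ref{p:cdi}, any two solutions satisfy \eqref{e:hyp} with $K=K(T,R)$, with $B=0$, and with a constant $A$ that does not depend on $R$. The weight $\varphi_R$ is bounded below on $B_{R_0}$ uniformly over $R$. By admissibility, $\exp(CK(T,R)^C)\,e^{-R/2}\to0$ as $R\to\infty$. This proves \eqref{e:stab}. For the last assertion, let $\tau\to0$ and then $R\to\infty$.
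\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:det}]
Proposition~\ref{p:trace} shows that (a) implies (b), and (b) clearly implies (c). Assume (c). Then $v(t_n+\cdot)$ is an $L^m$-solution for the time-shifted coefficients, with trace $v(t_n)$. Proposition~\ref{p:Lm} and \eqref{e:thermic} bound $\int_{t_n}^{t_n+T_0}\int_{B_R}|v|^m$ uniformly over $n$, and (a) follows.

Existence is given by Theorem~\ref{t:exist}. Two solutions that converge in $\cE$ to the same limit are $L^m$-solutions with the same trace. They coincide by Proposition~\ref{p:trace} and Theorem~\ref{t:uniq}. Continuity follows from Theorem~\ref{t:exist} and uniqueness.
\end{proof}

By uniqueness, the whole sequence converges in Theorem~\ref{t:exist} whenever the limiting coefficients are admissible. In particular, the solutions of Theorem~\ref{t:main} are measurable functions of the noise.

\section{Non-uniqueness for data attained as distributions}\label{s:non}

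In this section and the next, $d=2$ and \eqref{e:v} is the equation \eqref{e:v2}, so that $a$ is constant and $b=0$. Here we fix a realisation for which the coefficients are admissible. We write $v^\phi$ for the $L^m$-solution with trace $\phi$, and
\[
\|f\|_{*,R}=\sup\big\{\langle f,\chi\rangle:\chi\in C^\infty_c(B_R),\ \|\chi\|_{C^1}\le1\big\}\le\|f\|_{L^1(B_R)} .
\]
The next lemma says that a fast oscillation of amplitude $N^{2/m}$ at frequency $N$ can turn any smooth datum into any other one, almost instantly. The profile $\cos y+\cos2y$, and the transfer from high to low frequencies that it creates, come from \cite{COW}. We then chain infinitely many such transfers, as in the inverse cascades of \cite{CP,CL}.

\begin{lem}[One step of the cascade]\label{l:step}
Let $\psi,\psi'\in C^\infty_c(\R^2)$, $R\ge1$ and $\eta\in(0,1)$. There are $\phi\in C^\infty_c(\R^2)$ and $\tau\in(0,\eta)$ such that:
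\begin{enumerate}
\item $\|\phi-\psi'\|_{*,R}\le\eta$;
\item for $t\le\tau$, $v^\phi(t)$ is within $\eta$ of the segment $[\psi',\psi]$ for the seminorm $\|\cdot\|_{*,R}$;
\item for $\tau\le t\le R$, $\|v^\phi(t)-v^\psi(t)\|_{L^1(B_R)}\le\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step 1.} By \eqref{e:stab}, there are $R'\ge R+4$ and $\eta'\in(0,\eta)$, independent of $\tau$ and $\phi$, such that (3) holds as soon as
\begin{equation}\label{e:target}
\|v^\phi(\tau)-v^\psi(\tau)\|_{L^1(B_{R'})}\le\eta'.
\end{equation}
Let $\zeta(\sigma,y)=e^{-\sigma}\cos y+e^{-4\sigma}\cos2y$. Let $U$ be the $2\pi$-periodic solution of $(\partial_\sigma-\partial_y^2)U=\zeta^m$ with $U(0,\cdot)=0$, and let $M(\sigma)$ be the mean of $U(\sigma,\cdot)$. The mean of $\zeta^m$ is positive. Indeed, the Fourier coefficients of $\zeta$ are non-negative, and $0=1+1-2+(1-1)+\dots+(1-1)$ is a sum of $m$ of its frequencies. Hence $M$ increases from $0$ to some $M_\infty\in(0,\infty)$. The functions $\zeta$ and $U-M_\infty$ are $O(e^{-\sigma})$, and so are their derivatives.

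Since $m$ is odd, we can find $c\in C^\infty_c(\R^2)$ such that $\psi''=\psi'-aM_\infty c^m$ satisfies $\|\psi''-\psi\|_{L^1}\le\eta'/4$. For $N\ge1$, define
\[
\pi_N=N^{2/m}c(x)\,\zeta(N^2t,Nx_1),\qquad v^*_N=\psi'+\pi_N-a\,c(x)^m\,U(N^2t,Nx_1),
\]
and let $\phi_N=v^*_N(0)$.

\step2 In $\cL v^*_N+a\pi_N^m$, the terms in which no derivative falls on $c$ or $\psi'$ cancel. Thus, uniformly over $N\ge1$ and $t\le1$,
\[
|\cL v^*_N+a\pi_N^m|\ls1+N^{1+2/m}e^{-N^2t}\ls t^{-1/2-1/m}.
\]
For $\rho\le\sqrt t/16$, we also have
\[
\|\pi_N\|_{5/4;z,\rho}\ls N^{2/m}(1+N^2t)e^{-N^2t/2}\ls\rho^{-2/m},\qquad\|v^*_N-\pi_N\|_{5/4;z,\rho}\ls1 .
\]
It follows that for $z\in(0,1]\times B_{R'+1}$,
\[
\|\cL v^*_N-\Psi(v^*_N)\|_{-2/3;z,\rho}\ls\rho^{-1-2/m}+\rho^{-\gamma-2(m-1)/m}\ls\rho^{\kappa-2},
\]
where now $\kappa=\min(1-\frac2m,\frac2m-\gamma)>0$. By Proposition~\ref{p:trace}, $v^{\phi_N}(s)-v^*_N(s)\to0$ in $L^1_\loc$ as $s\to0$. Proposition~\ref{p:L1} therefore gives a constant $C$, independent of $N$, such that
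\begin{equation}\label{e:close}
\|v^{\phi_N}(t)-v^*_N(t)\|_{L^1(B_{R'})}\le Ct^{\kappa/2}\qquad(t\le1).
\end{equation}

\step3 Choose $\tau<\eta$ such that $C\tau^{\kappa/2}\le\eta'/4$ and $\|v^\psi(\tau)-\psi\|_{L^1(B_{R'})}\le\eta'/4$. As $N\to\infty$, $v^*_N(\tau)$ tends uniformly to $\psi''$. Hence \eqref{e:target} holds for $\phi=\phi_N$ and large $N$. The functions $\zeta$ and $U-M$ have mean zero in $y$, so an integration by parts gives
\[
\sup_{t\ge0}\big\|v^*_N(t)-\big(\psi'-aM(N^2t)c^m\big)\big\|_{*,R}\ls N^{2/m-1}.
\]
The function $\psi'-aM(N^2t)c^m$ lies on the segment $[\psi',\psi'']$, and equals $\psi'$ at $t=0$. Together with \eqref{e:close}, this yields (1) and (2) for large $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:non}]
Let $\psi_k\in C^\infty_c$ tend to $X_0$ in $\mathcal D'$. Fix any $\phi_0\in C^\infty_c$ and $\eta\in(0,1)$, and set $\tau_0=1$. For $k\ge1$, let $\phi_k$ and $\tau_k$ be given by Lemma~\ref{l:step} with $\psi=\phi_{k-1}$, $\psi'=\psi_k$, $R=k$, and with $\min(2^{-k}\eta,\tau_{k-1})$ in place of $\eta$. The times $\tau_k$ decrease to $0$. By (3) and Proposition~\ref{p:cdi}, the sequence $v^{\phi_k}$ converges to a solution $v$.

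Let $k\ge2$ and $t\in[\tau_{k+1},\tau_k]$. By (3), $\|v(t)-v^{\phi_k}(t)\|_{L^1(B_k)}\le2^{-k}$. By (2) and (1), $v(t)$ is therefore within $2^{2-k}$ of the segment $[\psi_k,\psi_{k-1}]$ for the seminorm $\|\cdot\|_{*,k-1}$. Hence $v(t)\to X_0$ in $\mathcal D'$, and the same holds for $X=Z+v$.

Finally, $\|v(t)-v^{\phi_0}(t)\|_{L^1(B_1)}\le\eta$ for $t\in[\eta,1]$. Take $n$ choices of $\phi_0$ with distinct restrictions to $B_1$. For some small $t_0>0$, the corresponding functions $v^{\phi_0}(t_0)$ are distinct in $L^1(B_1)$. If $\eta$ is small enough, the construction then gives $n$ distinct solutions.
\end{proof}

\section{Arbitrary sequences of initial data}\label{s:seq}

Let $\mathcal U$ be the set of all classical solutions of $\cL u=P(u)$ on $(0,\infty)\times\R^2$. This equation is the case of constant coefficients in \eqref{e:v}. By Proposition~\ref{p:cdi}, $\mathcal U$ is compact for locally uniform convergence, and
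\begin{equation}\label{e:pot}
-C\le-P'(u)\le C(1+t^{-1})\qquad\text{uniformly over }u\in\mathcal U .
\end{equation}
A general $u\in\mathcal U$ is not a good approximate solution of \eqref{e:v2}, because the term $P'(u)Z$ need not be integrable at $t=0$. We remove this term with a Gaussian correction.

\begin{lem}[The Gaussian correction]\label{l:gauss}
For every $u\in\mathcal U$, there is a centred Gaussian field $\Gamma_u$, linear in $\xi$, which almost surely belongs to $\cC^{4/3}_\loc((0,\infty)\times\R^2)$ and solves
\begin{equation}\label{e:Gamma}
\cL\Gamma_u=P'(u)(\Gamma_u+Z).
\end{equation}
For $z\in(0,1]\times\R^2$, it has the following properties.
\begin{enumerate}
\item $\E\,\Gamma_u(z)^2\le C$, uniformly over $u$ and $z$.
\item If $u^n\to u$ in $\mathcal U$, then $\E\,(\Gamma_{u^n}(z)-\Gamma_u(z))^2\to0$.
\item If $u$ is bounded, then $\E\,\Gamma_u(z)^2\le C(u)\,t^2$.
\end{enumerate}
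\end{lem}

\begin{proof}
For $z'=(s,y)$ with $0<s<t$, let $p_u(z,z')$ be the fundamental solution of $\cL-P'(u)$. By the Feynman--Kac formula, $p_u(z,z')/p(z-z')$ is the expectation of $\exp\int_s^tP'(u)$ along a Brownian bridge from $z'$ to $z$. For bounded $t$, \eqref{e:pot} thus gives
\begin{equation}\label{e:FK}
|p_u(z,z')-p(z-z')|\ls p(z-z')\min\Big(1,\frac{t-s}s\Big).
\end{equation}
We set $\Gamma_u(z)=\int_{0<s<t}\big(p_u(z,z')-p(z-z')\big)\,\xi(dz')$. Since $\int p(t,x)^2dx=(8\pi t)^{-1}$,
\[
\E\,\Gamma_u(z)^2\ls\int_0^t\min\Big(1,\frac{t-s}s\Big)^2\frac{ds}{t-s}\ls1 .
\]
If $u^n\to u$, then $p_{u^n}\to p_u$ pointwise, and (2) follows by dominated convergence. If $u$ is bounded, then the minimum in \eqref{e:FK} can be replaced by $C(u)(t-s)$, which gives (3).

We have $\Gamma_u+Z=\int p_u\,d\xi$, so $(\cL-P'(u))(\Gamma_u+Z)=\xi$ by the stochastic Fubini theorem. This is \eqref{e:Gamma}. A measurable version of $\Gamma_u$ is locally in every $L^k$, $k<\infty$. The right-hand side of \eqref{e:Gamma} is thus in $\cC^{-2/3}_\loc$, and the Schauder estimate gives the regularity.
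\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:seq}]
Write $v^n=X^n-Z$. By the density of $C^\infty_c$ in $\cE$ and the continuity of both solution maps, we can assume that $X^n_0\in C^\infty_c$ for each $n$. Each $u^n$ is then bounded. We take $\gamma=\nu/(2m)$ and $k=4/\gamma$.

\step1 We show that $u+\Gamma_u$ is an approximate solution, uniformly over $u\in\mathcal U$. Fix $R\ge4$, and let $O=(0,1)\times B_{R+2}$. Let $K$ be a random variable that bounds the norms $\|Z^{:j:}\|_{-\gamma,O}$ for $j\le m$, as well as $K(1,R+1)$ for both equations. Set $\Lambda_u=K+\|\Gamma_u\|_{L^k(O)}$. By (1), the family $(\Lambda_u)_{u\in\mathcal U}$ is tight.

Let $z\in(0,1]\times B_{R+1}$ and $\rho\le r(t)/2$. Proposition~\ref{p:cdi} gives $\|P'(u)\|_{5/4;z,2\rho}\ls\rho^{-2}$. By \eqref{e:Gamma}, Lemma~\ref{l:int} and H\"older's inequality,
\[
\|\Gamma_u\|_{4/3;z,\rho}\ls[\Gamma_u]_{z,2\rho}+K\rho^{-\gamma}\ls\Lambda_u\rho^{-\gamma}.
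\]
Taylor's formula and \eqref{e:Gamma} give
\[
\Psi(u+\Gamma_u)-\cL(u+\Gamma_u)=\sum_{2\le i+j\le m}\frac{P^{(i+j)}(u)}{i!\,j!}\,\Gamma_u^i\,Z^{:j:}.
\]
The norm $\|\cdot\|_{-2/3;z,\rho}$ of this sum is at most $C\Lambda_u^m\rho^{-\nu(m-2)-m\gamma}=C\Lambda_u^m\rho^{\nu/2-2}$. Hence the pair $(v^n,\,u^n+\Gamma_{u^n})$ satisfies \eqref{e:hyp} on $B_{R+1}$, with $\kappa=\nu/2$ and with constants $A,B$ that are tight in $n$.

For fixed $n$, the difference $v^n-u^n-\Gamma_{u^n}$ tends to $0$ in $L^1_\loc$ in probability as $t\to0$, by Proposition~\ref{p:trace} and (3). It thus tends to $0$ almost surely along a sequence of times. Letting $\tau\to0$ along this sequence in Proposition~\ref{p:L1}, we obtain, for all $R$ and $\eta>0$,
\begin{equation}\label{e:rem}
\lim_{t\to0}\ \sup_n\ \P\big[\|(v^n-u^n-\Gamma_{u^n})(t)\|_{L^1(B_R)}>\eta\big]=0 .
\end{equation}

\step2 Assume that $u^n\to u$. By (1), (2) and \eqref{e:rem},
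\[
\lim_{\tau\to0}\ \limsup_{n,n'\to\infty}\P\big[\|v^n(\tau)-v^{n'}(\tau)\|_{L^1(B_R)}>\eta\big]=0 .
\]
In \eqref{e:stab}, the random constants $C_R$ and $\eps_R$ do not depend on $\tau$ or on the solutions. We let $n,n'\to\infty$, then $\tau\to0$, then $R\to\infty$. This shows that $(v^n)$ is Cauchy in probability in $C([t_0,T],L^1(B_{R_0}))$, for all $t_0>0$, $T$ and $R_0$. By Proposition~\ref{p:cdi}, it converges in probability, locally uniformly, to a solution $v^u$. By \eqref{e:rem},
\begin{equation}\label{e:char}
(v^u-u-\Gamma_u)(t)\to0\quad\text{in }L^1_\loc\text{, in probability, as }t\to0 .
\end{equation}
By Theorem~\ref{t:uniq}, this property determines $v^u$ almost surely. The limit therefore depends only on $u$.

\step3 Suppose that $v^u=v^{u'}$ almost surely. By \eqref{e:char}, $u-u'+(\Gamma_u-\Gamma_{u'})$ tends to $0$ in $L^1_\loc$ in probability as $t\to0$. The law of $\Gamma_u-\Gamma_{u'}$ is symmetric, so the same holds for $u-u'-(\Gamma_u-\Gamma_{u'})$. Adding the two, we get $u(t)-u'(t)\to0$ in $L^1_\loc$, and $u=u'$ by Theorem~\ref{t:uniq}.

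If $(v^n)$ converges in probability, then Step~2 and this injectivity show that $(u^n)$ has only one limit point in the compact set $\mathcal U$. Hence $(u^n)$ converges.
\end{proof}

\section{The three-dimensional model}\label{s:3d}

It remains to bring the $\Phi^4$ equation on $\R^3$ to the form \eqref{e:v}. The change of unknown is that of Jagannath and Perkowski \cite{JP}, who work on the torus. We derive it again because we need admissible coefficients. In particular, the exponent in the transformation must be bounded on the whole space. We achieve this with a position-dependent cutoff, an idea related to the localisation operators of \cite{GH}.

\subsection{Stochastic input}
Let $\xi$ be a white noise on $\R\times\R^3$, and let $\xi_\delta$ be its convolution with a smooth compactly supported mollifier at parabolic scale $\delta$. Let $\cK$ be the compactly supported truncation of the heat kernel used in \cite{H}. Then $\cL(\cK*f)-f$ is the convolution of $f$ with an element of $C^\infty_c$. Dropping $\delta$ from the notation, we set
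\begin{gather*}
Z=\cK*\xi_\delta,\qquad Z_2=Z^2-C_1,\qquad Z_3=Z^3-3C_1Z,\\
W=\cK*Z_3,\qquad H_0=\cK*Z_2,\qquad C_1=\E Z^2,\qquad C_2=\E[H_0Z_2].
\end{gather*}
A family of distributions $(F_z)$ has \emph{order $\beta$} if $|\langle F_z,\psi^\lambda_z\rangle|\ls\lambda^\beta$, uniformly over $\lambda\le1$ and test functions, and locally uniformly over $z$. We write $\beta^-$ for ``every exponent smaller than $\beta$''.

We use the convergence of the renormalised model \cite[Theorems~10.7 and~10.22, Proposition~9.5]{H} in the following form. We have $Z\in\cC^{(-1/2)^-}_\loc$, $Z_2\in\cC^{(-1)^-}_\loc$ and $Z_3\in\cC^{(-3/2)^-}_\loc$, hence $W\in\cC^{(1/2)^-}_\loc$ and $H_0\in\cC^{1^-}_\loc$. The families
\[
(W-W(z))Z,\qquad(H_0-H_0(z))Z_2-C_2,\qquad\mathsf A_z=(W-W(z))Z_2-3C_2Z
\]
have orders $0^-$, $0^-$ and $(-\frac12)^-$ respectively. As $\delta\to0$, all these objects converge in probability for the corresponding local seminorms, and the seminorms of the limits have moments of all orders. In addition, $Z$ converges as a continuous function of time with values in $B^{(-1/2)^-}_{\infty,\infty,\loc}\subset\cE$.

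These results are stated for periodic noise in \cite{H}. They carry over to $\R^3$ because $\cK$ is compactly supported, so each local seminorm only involves the noise in a bounded set. By stationarity and the Borel--Cantelli lemma, the seminorms of the limits on the unit ball around $z$ are almost surely $O(|z|^\eps)$ for every $\eps>0$. We call a bound \emph{tame} if it has these two features: the object converges in probability for the local seminorms concerned, and the seminorms of its limit grow more slowly than any power.

Let $(\chi_n)$ be a smooth partition of unity on $\R^{1+3}$ made of lattice translates of one function. Let $H_1=\sum_n\chi_nH_{0,n}$, where $H_{0,n}$ is the mollification of the \emph{limit} of $H_0$ at scale $c(1+N_n)^{-2}$, and $N_n$ is the $\cC^{1/2}$ norm of this limit on a unit neighbourhood of the support of $\chi_n$. The function $H_1$ is smooth and independent of $\delta$, and each of its derivatives grows more slowly than any power. We set
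\[
H=H_0-H_1,\qquad E=e^{3H},\qquad\mathsf B_z=(H-H(z))Z_2-C_2 .
\]
For small $c$, the limit of $H$ is bounded by $1$. Hence the bounds $H,E^{\pm1}\in\cC^{1^-}_\loc$ are tame, and so is the order $0^-$ of $\mathsf B$. We have $\cL H=Z_2+s_1$. Here and below, $s_1,s_2,s_3$ denote smooth functions, all of whose derivatives obey tame bounds.

\begin{lem}[Renormalised products]\label{l:prod}
Set
\begin{gather*}
I=|\nabla H|^2-C_2,\qquad S=E\,\big(WZ_2-3C_2(Z+W)\big),\\
Y=\cK*S,\qquad J=\nabla H\cdot\nabla Y-C_2EW .
\end{gather*}
The following bounds are tame: $I,J\in\cC^{0^-}_\loc$, $\ Y\in\cC^{1^-}_\loc$, and $ZW,ZW^2\in\cC^{(-1/2)^-}_\loc$.
\end{lem}

\begin{proof}
We use the reconstruction theorem (\cite[Theorem~3.10]{H}; see \cite{CZ} for this formulation). Suppose that $(F_z)$ has some order, and that for some $\sigma>0\ge\beta$,
\begin{equation}\label{e:coh}
|\langle F_{z'}-F_z,\psi^\lambda_z\rangle|\ls\lambda^\beta(\lambda+|z'-z|)^{\sigma-\beta}\qquad(|z'-z|\le1).
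\end{equation}
Then there is a unique distribution $F$ such that $F-F_z$ has order $\sigma$. It depends linearly, locally and continuously on the family, and $F(z)=F_z(z)$ when the family is a continuous function of both variables. Every estimate below is polynomial and locally Lipschitz in local seminorms that are already known to be tame. Tameness is therefore preserved, and we only need to check the exponents. For a function $f$, we write $\mathrm df=f(z')-f(z)$.

\step1 For every $z$,
\[
I=\mathsf B_z+(H-H(z))s_1-\tfrac12\cL\big((H-H(z))^2\big),
\]
and each of the three families has order $0^-$. Similarly, $ZW=(W-W(z))Z+W(z)Z$ has order $(-\frac12)^-$. The family $F_z=2W(z)ZW-W(z)^2Z$ has the same order, and
\[
F_{z'}-F_z=2\,\mathrm dW\,(W-W(z))Z-(\mathrm dW)^2Z .
\]
This satisfies \eqref{e:coh} with $\sigma=(\frac12)^-$. The reconstruction is $ZW^2$, which thus has order $(-\frac12)^-$.

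\step2 Now let $F_z=E(z)\big(W(z)Z_2+\mathsf A_z+3W(z)\mathsf B_z\big)$, so that $F_z(z)=S(z)$. The sum $W(z)Z_2+\mathsf A_z$ does not depend on $z$, and $\mathsf B_{z'}=\mathsf B_z-\mathrm dH\,Z_2$. Therefore
\[
F_{z'}-F_z=\mathrm dE\,\mathsf A_z+3\,\mathrm d(EW)\,\mathsf B_z+\Big[W(z)\big(\mathrm dE-3E(z')\mathrm dH\big)-3E(z')\,\mathrm dW\,\mathrm dH\Big]Z_2 .
\]
The square bracket is $O(|z'-z|^{(3/2)^-})$, so \eqref{e:coh} holds with $\sigma=(\frac12)^-$. Writing $M=EW\in\cC^{(1/2)^-}_\loc$, we conclude that
\begin{equation}\label{e:S}
S-M(z)Z_2\quad\text{has order }(-\tfrac12)^- .
\end{equation}
In particular, $S\in\cC^{(-1)^-}_\loc$ and $Y\in\cC^{1^-}_\loc$.

\step3 We show that $V=\nabla Y-M\nabla H$ belongs to $\cC^{(1/2)^-}_\loc$. Decompose $\cK=\sum_{i\ge0}\cK_i$ dyadically, so that $\nabla\cK_i$ is a bounded multiple of $2^{-i}$ times a test function at scale $2^{-i}$. Then
\[
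V=M\nabla H_1+\sum_iV_i,\qquad V_i(z)=\langle S-M(z)Z_2,\nabla\cK_i(z-\cdot)\rangle .
\]
Let $\eps>0$. By \eqref{e:S}, we have $|V_i|\ls2^{-i(1/2-\eps)}$. For $|z'-z|\le2^{-i}$, varying first the kernel and then $M$ gives
\[
|\mathrm dV_i|\ls|z'-z|\,2^{i(1/2+\eps)}+|z'-z|^{1/2-\eps}\,2^{i\eps}.
\]
Summing over $i$ yields $|\mathrm dV|\ls|z'-z|^{1/2-2\eps}$. Finally, $J=MI+V\cdot\nabla H$, and both products are in $\cC^{0^-}_\loc$.
\end{proof}

\subsection{The transformed equation}
Let $\delta>0$, let $X$ solve the equation in \eqref{e:Xdelta} for $t>0$, and set $\Theta=X-Z$ and $U=\Theta+W$. Expanding the cube gives
\[
\cL U=-(3Z_2+9C_2)U+3WZ_2-9C_2(Z-W)+\mathcal N,
\]
where $\mathcal N=-\Theta^3-3Z\Theta^2+\mu(Z+\Theta)+s_2$. Since $\cL E=E\,(3Z_2+3s_1-9|\nabla H|^2)$, we get
\[
\cL(EU)=-6\nabla H\cdot\nabla(EU)+(9I+3s_1)EU+3S+18C_2EW+E\mathcal N .
\]
Define $v=EU-3Y$, that is,
\begin{equation}\label{e:transf}
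X=Z-W+E^{-1}(v+3Y).
\end{equation}
The equation for $X$ is then equivalent to
\begin{equation}\label{e:v3}
\cL v=-6\nabla H\cdot\nabla v-18J+(9I+3s_1)(v+3Y)+E\mathcal N+s_3 .
\end{equation}
Substitute $\Theta=E^{-1}(v+3Y)-W$ in $\mathcal N$ and expand. Then \eqref{e:v3} takes the form \eqref{e:v} with $m=3$, $a=E^{-2}$ and $b=-6\nabla H$. Each $f_j$ is a sum of continuous functions and of products of one of $Z$, $ZW$, $ZW^2$, $I$, $J$ with an element of $\cC^{1^-}_\loc$, all with tame bounds. By Lemma~\ref{l:prod}, the coefficients converge in probability as $\delta\to0$, and their limits are admissible with $\gamma=\frac35$.

\begin{defi}
A \emph{solution} of the dynamic $\Phi^4$ model on $\R^3$ is a distribution $X$ of the form \eqref{e:transf}, where $Z,W,E,Y$ are the limiting objects and $v$ is a solution of \eqref{e:v} with the limiting coefficients.
\end{defi}

\begin{proof}[Proof of Theorem~\ref{t:3d}]
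The functions $E^{\pm1}$ are continuous in time with values in the space of locally $\frac34$-H\"older functions on $\R^3$. Multiplication is continuous from the product of this space with $\cE$ to $\cE$, because $\frac34>\frac23$. The processes $Z$, $W$ and $Y$ are continuous in time with values in $\cE$. By \eqref{e:transf}, $X(t)$ therefore converges in $\cE$, or is bounded in $\cE$ along a sequence $t_n\to0$, if and only if the same holds for $v(t)$. The two initial values are related by a homeomorphism of $\cE$. Moreover, $X-Z\in L^3_\loc$ if and only if $v\in L^3_\loc$. The first assertion now follows from Theorem~\ref{t:det}.

For $\delta>0$, equation \eqref{e:Xdelta} is itself of the form \eqref{e:v} with admissible coefficients. It thus has a unique $L^3$-solution $X_\delta$ with trace $X_0$. The function $v_\delta$ associated with $X_\delta$ by \eqref{e:transf} is an $L^3$-solution of \eqref{e:v3}. Every sequence $\delta\to0$ has a subsequence along which all the stochastic objects converge almost surely. Along it, the coefficients of \eqref{e:v3} converge, and the traces of $v_\delta$ converge in $\cE$ to that of $v$. By Theorem~\ref{t:exist} and uniqueness, $v_\delta\to v$ in $L^3_\loc$, and hence $X_\delta\to X$.
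\end{proof}

\end{document}
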